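\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\n}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Non-homogeneous Christoffel-Minkowski problems]{Uniqueness Theorems for Non-homogeneous Christoffel-Minkowski Problems via Lorentzian Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

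\begin{abstract}
By the Aleksandrov-Fenchel-Jessen theorem, each of the area measures $S_1,\dots,S_n$ determines a convex body in $\bbR^{n+1}$ up to translation. We find all linear combinations with this property: $a_1S_1+\dots+a_nS_n$ determines every convex body if and only if, up to a common sign, the sequence $a_1,2a_2,\dots,na_n$ is non-negative, log-concave and without internal zeros. No regularity or symmetry is assumed. For non-negative coefficients the condition says precisely that the associated curvature function has convex superlevel sets, and when it fails, uniqueness fails even for analytic, origin-symmetric bodies of positive curvature. As applications, we extend the existence theorem of Guan and Ma to non-homogeneous Christoffel-Minkowski problems and determine the monotone invariant valuations for which Aleksandrov's projection theorem holds.
\end{abstract}
\maketitle

\section{Introduction}

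We settle the uniqueness question for the problem of prescribing a linear combination of area measures. In the smooth case this is the equation
\begin{equation}\label{CM}
F(r):=\sum_{j=1}^n a_jH_j(r)=\phi,\qquad r=r[h]:=\n^2h+hg>0,
\end{equation}
for the support function $h$ of a convex body, posed on the round sphere $(\bbS^n,g,\n)$. Here $H_j=\si_j/\binom nj$ is the normalized $j$-th elementary symmetric polynomial of the principal radii. Bryan, Ivaki and Scheuer \cite[Thm.~2.4]{BIS} proved a constant rank theorem for such equations, in response to a question of Guan and Zhang \cite{GZ}. Their theorem allows arbitrary positive $a_1,\dots,a_\ell$, but it does not say whether a solution exists or is unique. We have two goals. The first is to find exactly those coefficients for which the solution is unique. The second is to use this to prove existence.

Throughout, $n\geq2$, a \emph{convex body} is a compact convex subset of $\bbR^{n+1}$ with interior points, and $B$ is the unit ball. We identify convex sets with their support functions, extend the mixed volume $V$ multilinearly to the space $\cD$ of differences of support functions, and write its arguments as a product. The space $\cD$ contains $C^2(\bbS^n)$, and the area measures are characterized by
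\[
\int_{\bbS^n}X\,dS_j(K)=(n+1)V(XK^jB^{n-j}),\qquad X\in\cD;
\]
see \cite[Ch.~5]{Sch}. For $0\neq a\in\bbR^n$ we put
\[
S_a(K):=\sum_{j=1}^na_jS_j(K),\qquad \Phi(K):=\sum_{j=1}^n\frac{a_j}{j+1}V(K^{j+1}B^{n-j}).
\]
Then $S_a(K)$ is the first variation of $(n+1)\Phi$, and it has density $F(r[h])$ if the support function $h$ of $K$ is of class $C^2$.

It is natural to expect that $S_a(K)$ determines $K$ whenever all $a_j\geq0$, since \eqref{CM} is then elliptic and each summand has this property. The following computation in $\bbR^4$ shows what goes wrong. At a ball, the second variation of $\Phi$ has one positive direction. On the other hand, if $E$ is a two-dimensional disc, then up to terms of lower degree in $s$,
\[
\Phi(sE+tB)=V(E^2B^2)\,s^2\left(\tfrac12a_1+a_2t+\tfrac32a_3t^2\right).
\]
At $t=0$ the Hessian of the right-hand side is positive definite if $3a_1a_3>4a_2^2$. In that case an eigenvalue of the linearized equation must pass through zero as the ball is flattened, and we will see that this produces two solutions. Our main result says that obstructions of this kind are the only ones.

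\begin{defn}
A finite sequence $(c_j)$ is \emph{log-concave} if it is non-negative and not identically zero, its positive terms have consecutive indices, and $c_j^2\geq c_{j-1}c_{j+1}$ for all $j$.
\end{defn}

\begin{thm}[Uniqueness for general convex bodies]\label{main}
Let $0\neq a\in\bbR^n$. The following are equivalent.
\begin{enumerate}[(i)]
\item One of the two sequences $\pm(a_1,2a_2,\dots,na_n)$ is log-concave.
\item Any two convex bodies $K,L$ with $S_a(K)=S_a(L)$ are translates of each other.
\end{enumerate}
\end{thm}

In the elliptic case, the same condition decides three questions about the smooth equation.

\begin{thm}[Uniqueness in the smooth category]\label{smooth}
Let $0\neq a\in[0,\infty)^n$. The following are equivalent.
\begin{enumerate}[(i)]
\item The sequence $(ja_j)$ is log-concave.
\item The map $h\mapsto F(r[h])$ is injective on the even, real analytic functions with $r[h]>0$.
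\item At every smooth $h$ with $r[h]>0$, the kernel of the linearized operator $\psi\mapsto F^{ij}r_{ij}[\psi]$ consists of the linear functions.
\item $F$ is quasi-concave on the non-negative symmetric matrices, i.e., its superlevel sets are convex.
\end{enumerate}
\end{thm}

For instance, for $c\geq0$ the function $\si_1+c\si_2+\si_3$ of the principal radii determines every closed, positively curved hypersurface of $\bbR^4$ up to translation if and only if $c\geq\frac12$.

\begin{rem}
The classical route to uniqueness is a Brunn-Minkowski inequality. It does not reach the whole range of Theorem~\ref{main}. By Corollary~\ref{BM} below, for $a_j\geq0$ the inequality
\[
\Phi((1-t)K+tL)\geq\min\{\Phi(K),\Phi(L)\},\qquad 0\leq t\leq 1,
\]
holds for all $K,L$ if and only if $(a_j)$ itself is log-concave. Thus for $a_j=1/j$ and $n\geq3$ the inequality is false, while uniqueness holds.
\end{rem}

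Uniqueness for a single $S_j$ is due to Aleksandrov and to Fenchel and Jessen; see \cite[Sec.~8.1]{Sch}. By Steiner's formula it carries over to the combinations $S_j(K+tB)$, $t\geq 0$, which for $n=2$ cover all non-negative coefficients. For $n=2$ there is also Aleksandrov's uniqueness theorem for general elliptic functions of the radii; see \cite{GWZ}. That theorem does not extend to $\bbS^3$, where non-uniqueness was recently found for a quotient of elementary symmetric polynomials \cite{Quot}. Regarding existence for a single $S_j$, the basic sufficient condition is that of Guan and Ma \cite{GM,STW}, and variational criteria were given in \cite{Par,Var}. Prescribing combinations of area measures is one of the motivations of \cite{GZ}. Curvature estimates for sums of Hessian operators have been obtained under concavity or real-rootedness assumptions, for example in \cite{LRW}. We are not aware of an earlier uniqueness criterion for $S_a$ with $n\geq 3$, nor of an earlier example of non-uniqueness with $a_j\geq0$.

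Our starting point is a known inequality, the generalized Aleksandrov-Fenchel inequality of Ross, S\"uss and Wannerer \cite{RSW}, which rests on the Lorentzian polynomials of Br\"and\'en and Huh \cite{BH}. It shows that under the log-concavity condition the second variation of $\Phi$ has only one positive direction. For uniqueness one also needs its kernel at non-smooth bodies. We show that this kernel is the intersection of the kernels of the summands, using a device that Ross and Toma \cite{RT} introduced for Schur classes. The planar argument of Gale and Nikaid\^o \cite{GN} then takes the place of the Brunn-Minkowski inequality.

Section~\ref{sec:appl} derives the applications from Theorems~\ref{main} and~\ref{smooth}. Section~\ref{sec:proof}, which is independent of it, studies the second variation and ends with the proofs of both theorems.

\section{Applications}\label{sec:appl}

In this section $0\neq a\in[0,\infty)^n$. From now on, $k$ and $\ell$ denote the smallest and the largest index $j$ with $a_j\neq0$.

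\begin{thm}[Non-homogeneous Christoffel-Minkowski problem]\label{existence}
Suppose $a_j>0$ for $k\leq j\leq\ell$. Let $0<\phi\in C^\infty(\bbS^n)$ satisfy $\int_{\bbS^n}x\phi(x)\,dx=0$ and
\begin{equation}\label{cond}
\n^2\phi^{-\frac1\ell}+\frac k\ell\,\phi^{-\frac1\ell}g\geq0.
\end{equation}
\begin{enumerate}[(i)]
\item If $(ja_j)$ is log-concave, then \eqref{CM} has a smooth solution. Up to translation it is the only convex body with $S_a(K)=\phi\,dx$.
\item If the inequality \eqref{cond} is strict, then \eqref{CM} has a smooth solution without any further condition on $a$.
\end{enumerate}
\end{thm}

For $k=\ell$ this is the theorem of Guan and Ma \cite{GM}, in the form completed by Sheng, Trudinger and Wang \cite{STW}; for $k=\ell=n$ see \cite{CY}. We use that case as the initial point of a continuity method. Condition \eqref{cond} is sufficient but not necessary, and we do not characterize the measures of the form $S_a(K)$. Multiplying by $\ell\phi^{1+1/\ell}$, we may write \eqref{cond} as
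\[
\omega:=k\phi g+\frac{\ell+1}{\ell}\frac{\n\phi\otimes\n\phi}{\phi}-\n^2\phi\geq0.
\]
So it follows from the hypothesis $\phi g-\n^2\phi\geq0$ of \cite[Thm.~2.4]{BIS}.

We write $F^{ij}$ and $F''$ for the first and second derivatives of $F$ as a function of a symmetric matrix, and use semi-colons for covariant derivatives. If $r\geq0$ and $F(r)>0$, then $\si_k(r)>0$ and so $(F^{ij})>0$. Moreover $kF\leq F^{ij}r_{ij}\leq\ell F$. Since $r$ is a Codazzi tensor, differentiating $F(r)=\phi$ twice gives
\begin{equation}\label{simons}
F^{ij}r_{pq;ij}=\phi_{;pq}-F''(\n_pr,\n_qr)+F^{ij}g_{ij}r_{pq}-F^{ij}r_{ij}g_{pq}.
\end{equation}

The first lemma shows that any failure of concavity on a level set of $F$ is confined to a bounded region.

\begin{lemma}\label{asymptotic}
Let $(a_k,\dots,a_\ell)$ range over a compact set of positive vectors. For each $C>0$ there is $R>0$ such that
\[
F''(\eta,\eta)\leq F^{-1}(F^{ij}\eta_{ij})^2\quad\text{for all symmetric }\eta
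\]
at every $r>0$ with $F(r)\leq C$ and $\tr r\geq R$.
\end{lemma}

\begin{proof}
For $k=1$ there is no such $r$ if $R$ is large, and for $k=\ell$ the claim is the concavity of $\log\si_k$. Let $1<k<\ell$. At a diagonal matrix with eigenvalues $\la_i$,
\[
F''(\eta,\eta)=\sum_{i\neq j}\frac{\partial^2F}{\partial\la_i\partial\la_j}(\eta_{ii}\eta_{jj}-\eta_{ij}^2),
\]
and the coefficients are non-negative. So it suffices to show that $\log F$, as a function of the eigenvalues, has non-positive Hessian.

Suppose this fails along a sequence with $\la_1\geq\dots\geq\la_n>0$ and $\la_1\to\infty$. As $\la_1\cdots\la_k$ is bounded, $\ep:=\la_k\to0$. After passing to a subsequence there is $1\leq p<k$ such that $\la_i/\ep\to\infty$ for $i\leq p$ and $\la_i/\ep\to\mu_i<\infty$ for $i>p$. Note that $\mu_i\geq1$ for $p<i\leq k$. Put $x'=(x_{p+1},\dots,x_n)$, $q=k-p$ and
\[
P_j(x):=\frac{\si_{k+j}(\la_1x_1,\dots,\la_px_p,\ep x')}{\la_1\cdots\la_p\,\ep^{q+j}}.
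\]
These polynomials converge to $x_1\cdots x_p\,\si_{q+j}(x')$. The point $x$ corresponding to $\la$ converges to $x^*=(1,\dots,1,\mu)$, where the limit of $P_0$ is positive. In the variables $x$, $F$ is a constant multiple of $P_0+c_1\ep P_1+c_2\ep^2P_2+\dots$, with bounded $c_j$ and with $c_1$ bounded away from zero. Since $\log P_0$ is concave, for $c_1\ep\leq1$ we have
\begin{align*}
D^2\log F&=D^2\log P_0+c_1\ep D^2(P_1/P_0)+O(\ep^2)\\
&\leq c_1\ep\, D^2(\log P_0+P_1/P_0)+O(\ep^2).
\end{align*}
The function in the last bracket converges smoothly near $x^*$ to
\[
\sum_{i\leq p}\log x_i+\log\si_1(x')+\sum_{j=2}^q\log\frac{\si_j}{\si_{j-1}}(x')+\frac{\si_{q+1}}{\si_q}(x').
\]
Every summand is concave near $x^*$; see \cite[Sec.~2]{HS}. A null direction $\zeta$ of the Hessian therefore has $\zeta_i=0$ for $i\leq p$ and $\si_1(\zeta')=0$. In such a direction the second derivative of $\si_2/\si_1$ is $-|\zeta'|^2/\si_1$. Either this quotient or its logarithm occurs in the sum, so $\zeta=0$. Hence $D^2\log F<0$ for small $\ep$, a contradiction.
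\end{proof}

The second lemma is the viscosity computation of \cite[Sec.~1]{BIS}, carried out for our $F$.

\begin{lemma}\label{viscosity}
Let $h$ be smooth with $r\geq0$ and $F(r)=\phi$. Let the smooth function $\xi$ touch the least eigenvalue $\la_1$ of $r$ from below at $x_0$, and let $e_1$ be a corresponding unit eigenvector. Then at $x_0$,
\[
F^{ij}\xi_{;ij}\leq-\omega(e_1,e_1)+F^{ij}g_{ij}\,\xi+c|\n\xi|,
\]
where $c$ depends only on $a$, $\phi$ and $\|h\|_{C^3}$.
\end{lemma}

\begin{proof}
Diagonalize $r$ at $x_0$, with $\la_1=\dots=\la_m<\la_{m+1}\leq\dots\leq\la_n$. By \cite[Lem.~5]{BCD}, $r_{ij;p}=\delta_{ij}\xi_{;p}$ for $i,j\leq m$, and
\[
\xi_{;ii}\leq r_{11;ii}-2\sum_{j>m}\frac{(r_{1j;i})^2}{\la_j-\la_1}.
\]
Let $\eta_{ij}=r_{ij;1}$ for $i,j>m$ and $\eta_{ij}=0$ otherwise. The Codazzi equation gives $|\n_1r-\eta|\leq c|\n\xi|$. Hence by \eqref{simons},
\[
F^{ij}\xi_{;ij}\leq\phi_{;11}-k\phi-F''(\eta,\eta)-2\sum_{i,j>m}\frac{F^{ii}\eta_{ij}^2}{\la_j}+F^{ij}g_{ij}\xi+c|\n\xi|.
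\]
At positive diagonal matrices, the inverse concavity of $H_p^{1/p}$ (see \cite{And}) reads
\begin{equation}\label{invconc}
H_p''(\eta,\eta)+2\sum_{i,j}\frac{H_p^{ii}\eta_{ij}^2}{\la_j}\geq\frac{p+1}{p}\frac{(H_p^{ij}\eta_{ij})^2}{H_p}.
\end{equation}
We apply this at $r+\ep g$, sum with weights $a_p$, use the Cauchy-Schwarz inequality and let $\ep\to0$. The result is
\[
F''(\eta,\eta)+2\sum_{i,j>m}\frac{F^{ii}\eta_{ij}^2}{\la_j}\geq\frac{\ell+1}{\ell}\frac{(F^{ij}\eta_{ij})^2}{\phi}.
\]
Since $|F^{ij}\eta_{ij}-\phi_{;1}|\leq c|\n\xi|$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence}]
We normalize $h$ to be $L^2$-orthogonal to the linear functions and indicate this by a subscript $\perp$. Area measures have centroid zero, so $h\mapsto F(r[h])$ maps $\{h\in C^{2,\alpha}_\perp\colon r[h]>0\}$ to $C^\alpha_\perp$. By ellipticity it is a smooth Fredholm map of index zero, and solutions of \eqref{CM} are smooth.

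We first bound $r$, uniformly for $(a_k,\dots,a_\ell)$ in a compact set of positive vectors. Maclaurin's inequalities give $\phi\leq\sum_ja_jH_k^{j/k}$ and $F^{ij}g_{ij}\geq ka_kH_k^{(k-1)/k}$. Thus $F^{ij}g_{ij}$ has a positive lower bound. At a maximum of $\tr r$, either $\tr r\leq R$, or by \eqref{simons} and Lemma~\ref{asymptotic},
\[
0\geq\Delta\phi-\phi^{-1}|\n\phi|^2+F^{ij}g_{ij}\tr r-n\ell\phi.
\]
So $\tr r=\Delta h+nh\leq C$. With $r>0$ and the normalization, this bounds $h$ in $C^2$. Also, $r$ takes values in the compact set
\[
\mathcal A=\{A\geq0\colon\tr A\leq C,\ F(A)\geq\min\phi\},
\]
on which $F$ is uniformly elliptic.

(i) Consider the coefficients $\tau^{\ell-j}a_j$, $j\leq \ell$, for $0\leq\tau\leq1$. They all satisfy the log-concavity condition. Let $I$ be the set of $\tau$ for which \eqref{CM} is solvable. Since $k\leq\ell$, the known case of a single term gives $0\in I$. By Theorem~\ref{smooth}(iii) and the implicit function theorem, $I$ is open. It remains to show that $I\cap(0,1]$ is closed in $(0,1]$.

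For $A\in\mathcal A$ let $N_A(x)$ be the positive multiple of $A$ with $F(N_A(x))=\phi(x)$. It is smooth in $x$, uniformly in $A$. Work in a local orthonormal frame. By Theorem~\ref{smooth}(iv), $F\geq\phi(x)$ on the segment from $N_A(x)$ to $r(x)$. Therefore
\[
\min_{A\in\mathcal A}F^{ij}(N_A)\,(r[h]-N_A)_{ij}=0,
\]
the minimum being attained at $A=r(x)$. This is a uniformly elliptic Bellman equation with uniformly smooth coefficients. The Evans-Krylov and Schauder estimates \cite{CC} bound all derivatives of $h$, locally uniformly in $\tau\in(0,1]$.

A limit of solutions is thus a smooth solution with $r\geq0$. By Lemma~\ref{viscosity} and the strong maximum principle for viscosity solutions \cite{BD}, either $\la_1>0$ or $\la_1\equiv0$. At a maximum of $\phi$ we have $\omega>0$, so Lemma~\ref{viscosity} with $\xi=0$ excludes the second case. Hence $1\in I$. Uniqueness is Theorem~\ref{main}.

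(ii) Join $a$ by a segment to the vector $a^0$ with $a^0_j=1/j$ for $k\leq j\leq\ell$ and $a_j^0=0$ otherwise. At a minimum of $\la_1$ we apply Lemma~\ref{viscosity} with constant $\xi$. Since $\omega>0$, we get $C^{-1}g\leq r\leq Cg$ for all solutions along the segment. The hypersurface is then locally the graph of a function $u$ with $C^{-1}\leq D^2u\leq C$. In a suitable frame, $r^{-1}$ is linear in $D^2u$ with coefficients depending on $Du$. By \eqref{invconc} the map $A\mapsto F(A^{-1})$ is convex, so the Evans-Krylov and Schauder estimates apply to $u$. Hence the set of all solutions along the segment is compact. For $a^0$ there is exactly one solution by (i), and it is non-degenerate by Theorem~\ref{smooth}(iii). Homotopy invariance of the mod $2$ degree of Fredholm maps \cite{Sm} gives a solution for $a$.
\end{proof}

Aleksandrov's projection theorem says that an origin-symmetric convex body is determined by the $j$-th intrinsic volumes of its hyperplane projections, for any fixed $1\leq j\leq n$. Let $v$ be the mixed volume and $B^n$ the unit ball in dimension $n$, and put $\varphi_a(C)=\sum_ja_jv(C^j(B^n)^{n-j})$. By Hadwiger's theorem, the $\varphi_a$ with $a_j\geq0$ are, up to additive constants, all increasing, motion invariant valuations.

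\begin{cor}[Projection theorem]
The function $u\mapsto\varphi_a(K|u^\perp)$ on $\bbS^n$ determines every origin-symmetric convex body $K$ among such bodies if and only if $(ja_j)$ is log-concave.
\end{cor}

\begin{proof}
We have $\varphi_a(K|u^\perp)=\frac12\int|\langle u,x\rangle|\,dS_a(K,x)$, and an even measure is determined by these integrals; see \cite[Secs.~3.5, 5.3]{Sch}. Now apply Theorems~\ref{main} and~\ref{smooth}.
\end{proof}

\section{A Lorentzian Approach}\label{sec:proof}

Lorentzian polynomials form a class of homogeneous polynomials with non-negative coefficients, in which we include zero. We only need the following facts, all from \cite[Secs.~2, 3.1, 4.1]{BH}.
\begin{enumerate}
\item[(L1)] The volume of $\sum w_iC_i$, for compact convex sets $C_i$, and the determinant of $\sum w_iC_i$, for non-negative symmetric matrices $C_i$, are Lorentzian polynomials in $w$.
\item[(L2)] A Lorentzian quadratic form has at most one positive eigenvalue.
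\item[(L3)] Linear forms with non-negative coefficients are Lorentzian, and so are products of Lorentzian polynomials.
\item[(L4)] If $(c_j)$ is log-concave, then $\sum_jc_j\frac{\xi^{e-j}\eta^{j}}{(e-j)!\,j!}$ is Lorentzian.
\item[(L5)] Let $T$ be a linear operator on the polynomials of degree at most $d$ in each variable $z_i$, which lowers the total degree by a fixed number. If $T\big(\prod_i(z_i+u_i)^d\big)$, computed with the $u_i$ as constants, is a Lorentzian polynomial in $(z,u)$, then $T$ maps Lorentzian polynomials to Lorentzian polynomials.
\end{enumerate}

We call a symmetric bilinear form $Q$ \emph{hyperbolic} if it is not positive definite on any two-dimensional subspace. If in addition $Q(W,W)>0$, then $Q\leq0$ on the $Q$-orthogonal complement of $W$. The Cauchy-Schwarz inequality on that complement shows that
\begin{equation}\label{null}
Q(X,W)=Q(X,X)=0\quad\Longrightarrow\quad X\in\ker Q,
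\end{equation}
where $\ker Q=\{X\colon Q(X,\cdot)=0\}$.

Let $\cE$ be a vector space spanned by a convex cone $\cC$. We call a symmetric $d$-linear form $V$ on $\cE$ \emph{Lorentzian} if $w\mapsto V((\sum w_iC_i)^d)$ is Lorentzian for every finite family in $\cC$. By (L1), the mixed volume on $\cD$ is an example with $d=n+1$, and the mixed discriminant is one with $d=n$. Part (1) of the next lemma is a case of the inequality in \cite{RSW}; we include its short proof. The extra variable in part (2) is the analogue of the projective factor used in \cite{RT}.

\begin{lemma}\label{hodge}
Let $V$ be Lorentzian of degree $d\geq2$ and let $M,N\in\cC$.
\begin{enumerate}
\item If $(c_0,\dots,c_{d-2})$ is log-concave, then the bilinear form
\[
(X,Y)\mapsto\sum_jc_jV(XYM^jN^{d-2-j})
\]
is hyperbolic.
\item If $(c_0,\dots,c_{d-1})$ is log-concave and $\Lambda(X):=\sum_jc_jV(XM^jN^{d-1-j})$ is not identically zero, then
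\[
\Lambda(X)=0\quad\Longrightarrow\quad R(X):=\sum_jjc_jV(X^2M^{j-1}N^{d-1-j})\leq0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $W=\sum w_iC_i$ with $C_i\in\cC$. The polynomial $f(w,x,y)=V((W+xM+yN)^d)$ is Lorentzian. Define
\[
Tf:=\sum_jc_j\,\partial_x^j\partial_y^{d-2-j}f\big|_{x=y=0}=\frac{d!}{2}\sum_jc_jV(W^2M^jN^{d-2-j}).
\]
The operator $T$ sends $(x+\xi)^d(y+\eta)^d\prod_i(w_i+u_i)^d$ to
\[
(d!)^2\prod_i(w_i+u_i)^d\sum_jc_j\frac{\xi^{d-j}\eta^{j+2}}{(d-j)!\,(j+2)!},
\]
which is Lorentzian by (L3) and (L4). By (L5) and (L2), $Tf$ has at most one positive eigenvalue. Any two elements of $\cE$ lie in the span of finitely many $C_i$, so (1) follows.

(2) By (L3), the polarization of $(X,z)\mapsto zV(X^d)$ is Lorentzian of degree $d+1$ on $\cE\times\bbR$, with cone $\cC\times[0,\infty)$. Applying (1) to $(M,1)$ and $(N,0)$ shows that the quadratic form $R(X)+2z\Lambda(X)$ is hyperbolic. Suppose $\Lambda(X)=0$ and $R(X)>0$. Then $(0,1)$ is null and orthogonal to the positive vector $(X,0)$. By \eqref{null} it lies in the kernel. This means $\Lambda=0$, a contradiction.
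\end{proof}

Now let $V$ be the mixed volume or the mixed discriminant; in the second case $B$ stands for the identity matrix. For $\ga_1,\dots,\ga_d\geq0$, not all zero, consider
\[
\Psi(M)=\sum_{p=1}^d\ga_pV(M^pB^{d-p}).
\]
Both $\Phi$ and $F$ are of this form when $a_j\geq 0$. Let $E$ be an $m$-dimensional unit ball, respectively an orthogonal projection of rank $m$. Then $V(E^iB^{d-i})$ is positive for $i\leq m$ and zero for $i>m$. So, up to terms of lower degree in $s$,
\begin{equation}\label{leading}
\Psi(sE+tB)=V(E^mB^{d-m})\,s^mG(t),\qquad G(t):=\sum_{p\geq m}\binom pm\ga_pt^{p-m}.
\end{equation}
If $\ga_m>0=\ga_{m+1}$ and a later coefficient is positive, then $G=\ga_m+ct^e+\dots$ with $c>0$ and $e\geq2$. In that case
\begin{equation}\label{gap}
GG''/(G')^2\to\infty\quad\text{as }t\downarrow0.
\end{equation}

\begin{cor}\label{BM}
$\Psi$ is quasi-concave on $\cC$ if and only if $(p\ga_p)$ is log-concave.
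\end{cor}

\begin{proof}
Suppose $(p\ga_p)$ is log-concave. By continuity it suffices to work on the cone spanned by two convex bodies, respectively two positive definite matrices. Lemma~\ref{hodge}(2) with $c_j=(j+1)\ga_{j+1}$ says that $D^2\Psi\leq0$ on $\ker D\Psi$. Given $c>0$, define a one-homogeneous function $\rho$ by $\Psi(M/\rho(M))=c$. Where $\rho=1$, the form $D^2\rho$ has $M$ in its kernel and equals $D^2\Psi/D\Psi(M)$ on $\ker D\Psi$. Thus $\rho$ is concave and $\{\Psi\geq c\}=\{\rho\geq1\}$ is convex.

Conversely, let $\Psi$ be quasi-concave and $\ga_m>0$. Rescaling $s$ in \eqref{leading} shows that $s^mG(t)$ is quasi-concave for $s,t\geq0$. Hence $G^{-1/m}$ is convex, that is, $mGG''\leq(m+1)(G')^2$. At $t=0$ this gives $m\ga_m(m+2)\ga_{m+2}\leq((m+1)\ga_{m+1})^2$, and \eqref{gap} excludes internal zeros.
\end{proof}

We turn to the second variation of $\Phi$. Put $b_j=ja_j$ and $b_0=b_{n+1}=0$. At a convex body $M$ the second variation is the form
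\[
Q=Q^M:=\sum_{j=1}^nb_jQ_j,\qquad Q_j(X,Y):=V(XYM^{j-1}B^{n-j}),
\]
on $\cD$. Each $Q_j$ is hyperbolic by the Aleksandrov-Fenchel inequality. The next theorem is the main step in the proof of uniqueness.

\begin{thm}\label{kernel}
Let $(b_j)$ be log-concave and let $M$ be any convex body. Then $Q$ is hyperbolic and
\[
\ker Q=\bigcap_{j=k}^\ell\ker Q_j.
\]
\end{thm}

\begin{proof}
Hyperbolicity is Lemma~\ref{hodge}(1), and one inclusion is clear. Let $X\in\ker Q$ and put $x_j=V(XM^jB^{n-j})$. Then
\begin{equation}\label{xj}
Q_j(X,M)=x_j,\qquad Q_j(X,B)=x_{j-1},\qquad\sum_{j=k}^\ell b_jx_j=0.
\end{equation}
It suffices to show that $x_k=\dots=x_\ell=0$. Indeed, in that case $Q_j(X,X)\leq0$ for $k\leq j\leq\ell$. Since $Q(X,X)=0$, all these numbers vanish, and \eqref{null} gives $X\in\ker Q_j$.

We split
\[
(n+1)Q=Q'+Q'',\qquad Q':=\sum_jjb_jQ_j,\qquad Q'':=\sum_j(n+1-j)b_jQ_j.
\]
Apply Lemma~\ref{hodge}(2) to the pair $(M,B)$ with $c_j=b_j$, and to the pair $(B,M)$ with $c_j=b_{n+1-j}$. This gives
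\[
Q'\leq0\ \text{ on }\{Q(\cdot,M)=0\},\qquad Q''\leq0\ \text{ on }\{Q(\cdot,B)=0\}.
\]
Both hyperplanes contain $X$, and $Q(X,X)=0$. Hence $Q'(X,X)=Q''(X,X)=0$. By the Cauchy-Schwarz inequality, $Q'(X,\cdot)$ and $Q''(X,\cdot)$ vanish on the respective hyperplanes. So there are $\alpha,\beta\in\bbR$ with
\[
Q'(X,\cdot)=\alpha Q(M,\cdot),\qquad Q''(X,\cdot)=\beta Q(B,\cdot).
\]
Adding these equations shows that $\alpha M+\beta B\in\ker Q$.

\emph{Case 1: $\alpha=0$.} Then $X\in\ker Q'$. The sequence $(jb_j)$ satisfies the log-concavity inequalities strictly at every index $k\leq j\leq\ell$. For such $j$, the form $Q'+\ep Q_j$ is therefore hyperbolic for all small $\ep$ of either sign. It is positive on $M$, so its Gram determinant on $X,M$ is non-positive:
\[
\ep\,Q_j(X,X)\,Q'(M,M)+O(\ep^2)\leq0.
\]
Thus $Q_j(X,X)=0$ for $k\leq j\leq\ell$. If $x_{j-1}x_j\leq0$ for such a $j$, then $Q_j(X,W)=0$ for some convex combination $W$ of $M$ and $B$. Then \eqref{null} gives $X\in\ker Q_j$, so $x_{j-1}=x_j=0$, and the same reasoning applies to the neighbouring indices. Hence $x_{k-1},\dots,x_\ell$ either all vanish or all have the same strict sign. The latter contradicts \eqref{xj}.

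\emph{Case 2: $\alpha\neq0$.} Then the Gram determinant of $Q$ on $B,M$ vanishes. The numbers $v_j=V(M^jB^{n+1-j})$ form a positive log-concave sequence, and
\[
\begin{pmatrix}Q(B,B)&Q(B,M)\\Q(M,B)&Q(M,M)\end{pmatrix}=\sum_{i=0}^n\begin{pmatrix}b_{i+1}\\b_i\end{pmatrix}\begin{pmatrix}v_i&v_{i+1}\end{pmatrix}.
\]
By the Cauchy-Binet formula,
\[
0=\sum_{0\leq i<j\leq n}(b_{i+1}b_j-b_ib_{j+1})(v_{i+1}v_j-v_iv_{j+1}).
\]
Every bracket is non-negative by log-concavity. For $(i,j)=(k-1,\ell)$ the first bracket is $b_kb_\ell>0$, so $v_k/v_{k-1}=v_{\ell+1}/v_\ell=:\rho$. As the ratios are monotone, $v_j=\rho v_{j-1}$ for $k\leq j\leq\ell+1$. Thus for $k\leq j\leq\ell$ the element $M-\rho B$ is $Q_j$-orthogonal to $M$ and $B$, and it lies in $\ker Q_j$ by \eqref{null}. Pairing it with $X$ gives $x_j=\rho x_{j-1}$. Since $\rho>0$, \eqref{xj} forces $x_k=\dots=x_\ell=0$.
\end{proof}

Suppose $a_j\geq 0$ and $M$ has a smooth support function $h$ with $r[h]>0$. Then the linearized operator $L_h\psi:=F^{ij}r_{ij}[\psi]$ is elliptic, and
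\begin{equation}\label{LQ}
\int_{\bbS^n}\chi\,L_h\psi\,dx=(n+1)Q^M(\chi,\psi),\qquad\chi\in\cD,\ \psi\in C^2(\bbS^n).
\end{equation}
In particular $L_h$ is self-adjoint. We now make the computation from the introduction rigorous.

\begin{thm}\label{nonunique}
Let $0\neq a\in[0,\infty)^n$ and suppose $(b_j)$ is not log-concave. Then there are even analytic functions $h_+\neq h_-$ with $r[h_\pm]>0$ and $F(r[h_+])=F(r[h_-])$. Moreover, for some analytic $h$ with $r[h]>0$, the kernel of $L_h$ contains a non-zero even function.
\end{thm}

\begin{proof}
\emph{Step 1: two positive directions.} There is $1\leq j\leq n-2$ with $b_j>0$ such that either $b_jb_{j+2}>b_{j+1}^2$, or $b_{j+1}=0$ and a later term is positive. Put $m=j+1$ and apply \eqref{leading} to $\Phi$, for which $\ga_p=a_{p-1}/p$. We have
\[
G(0)=\frac{b_j}{m(m-1)},\qquad G'(0)=\frac{b_{j+1}}m,\qquad G''(0)=b_{j+2}.
\]
Using these values in the first case and \eqref{gap} in the second, we find $t\geq0$ with $(m-1)GG''>m(G')^2$. With $w=V(E^mB^{n+1-m})$, the Hessian determinant of $\Phi(sE+tB)$ in $(s,t)$ is
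\[
mw^2s^{2m-2}\big((m-1)GG''-m(G')^2\big)+O(s^{2m-3}).
\]
The diagonal entries are non-negative, so the Hessian is positive definite for some large $s$. By continuity of mixed volumes, this persists if $E$ is replaced by an ellipsoid $E'$ with $m$ semi-axes equal to $1$ and the others equal and small. Let $h_1$ be the support function of $M_1=sE'+tB$ and $h_\tau=1-\tau+\tau h_1$. For $0\leq\tau\leq1$ these functions are analytic, satisfy $r[h_\tau]>0$, and are invariant under $O(m)\times O(n+1-m)$. The form $Q^{M_1}$ is positive definite on the plane spanned by $E'$ and $B$.

\emph{Step 2: a simple eigenvalue changes sign.} From now on all functions are invariant under this group, and hence even. On such functions the eigenvalues of $L_\tau:=L_{h_\tau}$ are simple. To see this, let $L_\tau\psi=\nu\psi$ with $\psi=0$ on the orbit $\bbS^{m-1}\times\{0\}$. On a sufficiently thin tube around this orbit, $L_\tau-\nu$ satisfies the maximum principle. The boundary of the tube is a single orbit, so $\psi$ is constant there, and we may assume that the constant is non-negative. Then $\psi\geq0$ in the tube. The strong maximum principle gives $\psi=0$ in the tube, and analyticity gives $\psi\equiv0$. Thus an eigenfunction is determined by its value on that orbit.

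Let $\nu(\tau)$ be the second largest eigenvalue. It is continuous by the min-max principle. Since $L_0$ is a positive multiple of $\Delta+n$ acting on even functions, $\nu(0)<0$. By Step 1 and \eqref{LQ}, $\nu(1)>0$. A zero of $\nu$ proves the last assertion of the theorem.

\emph{Step 3: two solutions.} Let $\psi_\tau$ be the eigenfunction for $\nu(\tau)$ which has $L^2$-norm one and is positive on $\bbS^{m-1}\times\{0\}$. By simplicity and the Schauder estimates, it depends continuously on $\tau$ in $C^{2,\alpha}$. Consider the following equations for $(\psi,\nu)\in C^{2,\alpha}\times\bbR$:
\begin{equation}\label{secant}
\frac{F(r[h_\tau+\ep\psi])-F(r[h_\tau-\ep\psi])}{2\ep}=\nu\psi,\qquad\int_{\bbS^n}\psi^2\,dx=1.
\end{equation}
The quotient is a polynomial in $\ep$ with value $L_\tau\psi$ at $\ep=0$. So $(\psi_\tau,\nu(\tau))$ is a solution for $\ep=0$. The linearization there,
\[
(\chi,\mu)\mapsto\Big((L_\tau-\nu(\tau))\chi-\mu\psi_\tau,\ 2\int_{\bbS^n}\psi_\tau\chi\,dx\Big),
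\]
is an isomorphism onto $C^\alpha\times\bbR$, by simplicity and the Fredholm alternative. By the implicit function theorem along the compact interval $0\leq\tau\leq1$, these solutions extend continuously to solutions $(\psi(\tau,\ep),\nu(\tau,\ep))$ of \eqref{secant} for small $\ep$.

Fix a small $\ep>0$. Then $\nu(0,\ep)<0<\nu(1,\ep)$, so $\nu(\tau,\ep)=0$ for some $\tau$. The functions $h_\pm=h_\tau\pm\ep\psi(\tau,\ep)$ are distinct and satisfy $r[h_\pm]>0$ and $F(r[h_+])=F(r[h_-])$. The last identity is an analytic equation for $\psi$. It is elliptic, with leading coefficients $\ep F^{ij}(r[h_+])+\ep F^{ij}(r[h_-])$. Hence $h_\pm$ are analytic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
After a change of sign we may assume $a_\ell>0$.

Suppose $(b_j)$ is log-concave and $S_a(K)=S_a(L)$. Put $f(s,t)=\Phi(sK+tL)$ for $s,t\geq0$. Up to the factor $n+1$, the derivatives $f_s$ and $f_t$ are the integrals of the support functions of $K$ and $L$ against $S_a(sK+tL)$. Therefore
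\begin{equation}\label{ends}
Df(1,0)=Df(0,1).
\end{equation}
Away from the origin, $D^2f$ is the Gram matrix of $Q^{sK+tL}$ on $K,L$. Its entries are positive, and $\det D^2f\leq0$ by hyperbolicity. For $0\leq t\leq1$ we have
\[
f_s(0,t)\leq f_s(0,1)=f_s(1,0)\leq f_s(1,t).
\]
So there is a unique $s(t)\in[0,1]$ with $f_s(s(t),t)=f_s(1,0)$. The function $s(t)$ is smooth, with $s(0)=1$, $s(1)=0$ and $s'=-f_{st}/f_{ss}$. Along this curve,
\[
\frac{d}{dt}f_t(s(t),t)=\frac{\det D^2f}{f_{ss}}\leq0.
\]
By \eqref{ends} the values of $f_t$ at both ends agree, so this derivative vanishes identically.

Put $M_t=s(t)K+tL$ and $\dot M_t=s'(t)K+L\in\cD$. We have shown that $\dot M_t$ is $Q^{M_t}$-orthogonal to $K$ and $L$. By \eqref{null} it lies in $\ker Q^{M_t}$. Theorem~\ref{kernel} now gives, for every $X\in\cD$,
\[
\frac{d}{dt}V(XM_t^\ell B^{n-\ell})=\ell\,V(X\dot M_tM_t^{\ell-1}B^{n-\ell})=0.
\]
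Hence $S_\ell(K)=S_\ell(L)$. By the Aleksandrov-Fenchel-Jessen theorem, $K$ and $L$ are translates.

Now suppose $(b_j)$ is not log-concave. If all $a_j\geq0$, Theorem~\ref{nonunique} provides two distinct origin-symmetric bodies with the same measure, and these are not translates. It remains to treat the case where some $a_j$ is negative. Let $p(t)=\sum_ja_jt^j$ and $a_j(t)=p^{(j)}(t)/j!$. By Steiner's formula, for every compact convex $K$ and $t\geq0$,
\begin{equation}\label{steiner}
S_a(K+tB)=p(t)\,dx+S_{a(t)}(K).
\end{equation}
Let $t_*$ be the least $t\geq0$ at which $a_j(t)\geq0$ for all $j\geq1$. It exists because $a_\ell>0$, and $t_*>0$. By minimality, $a_j(t_*)=0$ for some $1\leq j<\ell$.

If $a_1(t_*)>0$, then $a(t_*)$ has an internal zero. Theorem~\ref{nonunique} gives two bodies with the same $S_{a(t_*)}$, and by \eqref{steiner} their parallel bodies at distance $t_*$ have the same $S_a$. If $a_1(t_*)=0$, let $J$ be a segment. Since $S_j(J)=0$ for $j\geq2$, \eqref{steiner} gives $S_a(J+t_*B)=S_a(t_*B)$. In both cases (ii) fails.
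\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
The equivalence of (i) and (iv) is Corollary~\ref{BM} for the mixed discriminant. By Theorem~\ref{nonunique}, each of (ii) and (iii) implies (i), and by Theorem~\ref{main}, (i) implies (ii).

Assume (i) and let $L_h\psi=0$. By \eqref{LQ} and Theorem~\ref{kernel}, $\psi\in\ker Q_\ell$. From here the argument is the classical one of Hilbert and Aleksandrov. Writing $\mathsf D$ for the mixed discriminant, we have $\mathsf D(r[\psi]\,r[h]^{\ell-1}g^{n-\ell})=0$ at every point. If $\ell=1$, this says $\Delta\psi+n\psi=0$, so $\psi$ is linear. If $\ell\geq2$, Aleksandrov's inequality for mixed discriminants \cite[Sec.~5.5]{Sch} gives
\[
\mathsf D(r[\psi]^2\,r[h]^{\ell-2}g^{n-\ell})\leq0,
\]
with equality only where $r[\psi]=0$. After a translation we have $h>0$. The integral of the left-hand side against $h$ is $(n+1)Q_\ell(\psi,\psi)=0$. Hence $r[\psi]\equiv0$ and $\psi$ is linear, which proves (iii).
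\end{proof}

\end{document}
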